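\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem*{examples}{Examples}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\S{\mathbb{S}}
\def\cA{\mathcal{A}}
\def\cN{\mathcal{N}}
\def\eps{\varepsilon}
\DeclareMathOperator{\arccot}{arccot}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

\begin{document}

\title{Isolated singularities of the special Lagrangian equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Special Lagrangian equation, isolated singularity, Cauchy problem, boundary regularity, Lawlor neck}
\subjclass[2020]{35J60, 35A21, 53C38}

\begin{abstract}
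We classify the non-removable isolated singularities of the special Lagrangian equation, for every phase and every dimension $n\geq 3$. For supercritical phases we also classify the entire solutions with finitely many singular points.
\end{abstract}

\maketitle

\section{Introduction}

This article deals with isolated singularities of the special Lagrangian equation
\begin{equation}\label{main}
F(D^2u):=\sum_{i=1}^n\arctan\lambda_i=\Theta,
\end{equation}
where $\lambda_1,\dots,\lambda_n$ are the eigenvalues of $D^2u$ and the \emph{phase} $\Theta\in(-n\pi/2,n\pi/2)$ is a constant. By Harvey and Lawson \cite{HL1}, the gradient graph $\{(x,Du(x))\}$ of a solution is a calibrated submanifold of $\C^n$. Changing $u$ to $-u$, one can assume $\Theta\geq0$. The phase is called subcritical, critical or supercritical when it is less than, equal to or greater than
$$\Theta_c=(n-2)\pi/2 .$$

Our solutions will be of class $C^2$ on a punctured ball $B_\rho^*=\{0<|x|<\rho\}$. No boundedness, convexity or growth condition is imposed at the origin. We call the singularity \emph{removable} if $u$ extends to a continuous viscosity solution in $B_\rho$. For $\Theta\geq\Theta_c$ such an extension is real analytic \cite{WY2}.

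For $n=2$ the situation is well understood. Equation \eqref{main} is then either the Laplace equation or, after adding a multiple of $|x|^2$ and scaling, the equation $\det D^2u=1$. J\"orgens \cite{Jo} found the solutions of the latter in the punctured plane, G\'alvez, Mart\'{\i}nez and Mira \cite{GMM} treated finitely many punctures, and the local classification is in \cite{ACG,GJM1}. For isolated singularities of the Monge-Amp\`ere equation in higher dimensions see \cite{Sa1,JX,HTW}.

For $n\geq3$, equation \eqref{main} no longer reduces to these, and its solutions need not be convex. Singular solutions can be cut out of the rotational examples of \cite{HL1} and of Lawlor's necks \cite{Law}. Symmetry and existence of solutions in $\R^n\setminus\{0\}$ were studied in \cite{LB}. Solutions of class $C^{1,\alpha}$ with a singular point were constructed for subcritical phases in \cite{NV,WY1}, and special Lagrangian submanifolds with several singular points in \cite{DG}. As far as we know, the non-removable isolated singularities of \eqref{main} had not been classified for any $n\geq3$. Our main result does this.

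\begin{theorem}\label{th1}
Let $n\geq3$ and $0\leq\Theta<n\pi/2$. Every solution $u\in C^2(B^*_\rho)$ of \eqref{main} extends continuously to the origin. Let $\cA_\Theta$ be the set of germs at the origin of the solutions that have $u(0)=0$ and a non-removable singularity.
\begin{enumerate}
\item If $\Theta<\Theta_c$, then $\cA_\Theta$ is empty.
\item If $\Theta=\Theta_c$, there is an explicit bijection between $\cA_\Theta$ and the set $\mathcal P$ of pairs $(f_0,f_1)$ of germs of real analytic functions at $0\in\R^{n-1}$ with $f_0(0)>0$.
\item If $\Theta>\Theta_c$, there is an explicit bijection between $\cA_\Theta$ and the set $\mathcal K$ of compact convex bodies of $\R^n$ whose boundary is real analytic and has positive principal curvatures.
\end{enumerate}
\end{theorem}

Some comments are in order. In case (3) the body $K$ is the subdifferential of $u$ at the origin, and the gradient graph extends analytically to the boundary $\{0\}\times\partial K$. In case (2) the solution is asymptotic to $c|x|^{(n-2)/(n-1)}$ with $c>0$. Its gradient graph then has a complete end asymptotic to the vertical plane $\{0\}\times\R^n$, and $(f_0,f_1)$ are Cauchy data of this end at infinity. In case (1) the extension need not be $C^2$, as the three-dimensional examples in \cite{NV,WY1} show. We do not study the finer regularity of those viscosity solutions.

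For supercritical phases we also obtain a global classification.

\begin{theorem}\label{th2}
Let $n\geq 3$, $\Theta>\Theta_c$, and let $p_1,\dots,p_k\in\R^n$ be distinct. For each quadratic polynomial $Q$ with $F(D^2Q)=\Theta$ and all $m_1,\dots,m_k\geq0$, there is exactly one solution $u$ of \eqref{main} in $\R^n\setminus\{p_1,\dots,p_k\}$ such that
$$u-Q\to0\ \text{ at infinity},\qquad \vol\partial u(p_j)=m_j\quad(j=1,\dots,k).$$
Every $C^2$ solution in $\R^n\setminus\{p_1,\dots,p_k\}$ is obtained in this way, and $p_j$ is removable if and only if $m_j=0$.
\end{theorem}

For $k=1$ we deduce a version of J\"orgens' theorem: the only non-quadratic solutions in $\R^n\setminus\{0\}$ come from Lawlor necks (Corollary \ref{cor}). The restriction on the phase in Theorem \ref{th2} is needed, since there are non-polynomial entire solutions of critical phase \cite{Wa,Li}.

The strategy of the proof is that of G\'alvez, Jim\'enez and Mira \cite{GJM2} for the prescribed mean curvature equation in Minkowski $3$-space. They reparametrize the solution so that the puncture becomes a boundary component, prove analyticity up to that boundary and non-degeneracy of the limit curve, and recover the solution from a Cauchy problem. The conformal parameters and nodal curves used there are two-dimensional tools. We replace the former by a Legendre transform, which is the Lewy-Yuan rotation \cite{Yu} up to normalization. It opens the puncture into the contact set of an obstacle problem, where the methods of \cite{Ca,KN,Lee} apply. We replace the latter by a Hopf lemma for the least eigenvalue of the Hessian, in the spirit of the constant rank theorem \cite{CF}.

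The critical phase needs a different treatment. Solutions are not semiconvex there, and the boundary component escapes to infinity. We first find the leading term of $u$, which is the fundamental solution of a Hessian equation, as in \cite{TW,Lab}. We then fill in the point at infinity by a Kelvin transform, a device used for exterior solutions of \eqref{main} in \cite{HM}, and pose the Cauchy problem at that point.

Section \ref{sec:pre} collects the known results that we use. In Section \ref{sec:rem} we prove continuity at the puncture and a removability criterion. Section \ref{sec:non} attaches Cauchy data to each non-removable singularity, and Section \ref{sec:ex} builds a singularity from such data. Section \ref{sec:cl} contains the proofs of Theorems \ref{th1} and \ref{th2}, together with the explicit examples.

\section{Special Lagrangian graphs in $\C^n$}\label{sec:pre}

From now on $n\geq3$. Put $\sigma=n\pi/2-\Theta$. With $\arccot:\R\to(0,\pi)$, equation \eqref{main} reads
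\begin{equation}\label{cot}
\sum_{i=1}^n\arccot\lambda_i=\sigma .
\end{equation}
The phase is critical if $\sigma=\pi$ and supercritical if $\sigma<\pi$. Solutions of class $C^2$ are real analytic \cite{HL1,Mo}. Sub- and supersolutions are understood in the viscosity sense, and a subsolution may take the value $-\infty$. We will use the following results.

\begin{enumerate}
\item[(A)] \emph{Comparison} \cite{HL2}. Let $D$ be a bounded open set. If a subsolution $u$ and a supersolution $v$ in $D$ are respectively upper and lower semicontinuous on $\overline D$, and $u\leq v$ on $\partial D$, then $u\leq v$ in $D$.

\item[(B)] \emph{Interior regularity} \cite{Yu,WY2}. Let $\Theta\geq\Theta_c$. The set $\{M:F(M)\geq\Theta\}$ is convex, and continuous viscosity solutions are real analytic. By the Evans-Krylov theorem, a sequence of solutions that is bounded in $C^2_{loc}$ is precompact in $C^2_{loc}$.

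\item[(C)] \emph{Exterior solutions} \cite{LLY}. If $\Theta>\Theta_c$ and $u$ is a smooth solution outside a ball, there is a unique quadratic polynomial $Q$ with $u-Q=O(|x|^{2-n})$, and $F(D^2Q)=\Theta$.

\item[(D)] \emph{Free boundaries} \cite{KN}. Let $\Gamma$ be a $C^1$ piece of the boundary of a domain $D$. Let $w\in C^2(D\cup\Gamma)$ solve an elliptic equation $G(D^2w)=\sigma$, with $G$ real analytic and $G(0)\neq\sigma$. If $w$ and $Dw$ vanish on $\Gamma$, then $\Gamma$ is real analytic and $w$ is real analytic up to $\Gamma$. (Both conclusions express the analyticity up to the boundary of the partial Legendre transform of $w$.)

\item[(E)] \emph{Small perturbations} \cite{Sa2}. Let $\mathcal F(M,x)$, $x\in B_1$, be continuous and non-decreasing in $M$, with $\mathcal F(0,x)=0$. Assume that it is uniformly elliptic and of class $C^2$ on $\{|M|\leq\delta\}\times B_1$. Then each solution of $\mathcal F(D^2f,x)=0$ with $|f|\leq\eps_0$ satisfies $\|f\|_{C^{2,\alpha}(B_{1/2})}\leq C$. Here $\eps_0,\alpha,C>0$ depend only on $n$, $\delta$, and the ellipticity constants and $C^2$ norm of $\mathcal F$ on that set.
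\end{enumerate}

If $\sigma<\pi$, the inequality $F(M)\geq\Theta$ implies $M>(\cot\sigma)I$. So, for a continuous subsolution $\psi$ on a convex open set, $\psi-\frac12\cot\sigma\,|x|^2$ is convex. The \emph{subdifferential}
\begin{equation}\label{subd}
\partial\psi(p)=\{q:\ \psi(p+x)\geq\psi(p)+q\cdot x+\tfrac12\cot\sigma\,|x|^2\ \text{ for all } x\}
\end{equation}
is then a nonempty compact convex set $K$, and $\psi(p+x)=\psi(p)+h_K(x)+o(|x|)$, where $h_K(x)=\max_{q\in K}q\cdot x$.

For $\sigma=\pi$ we will use the rotational examples of \cite{HL1} as barriers. Set
$$\gamma=\frac{n-2}{n-1}.$$
For $r>0$, the function $t\mapsto\im(t+ir)^n$ increases from $0$ to $\infty$ on $(r\cot\frac\pi n,\infty)$, with positive derivative. Given $c>0$, we define $t(r)$ in this interval, and then $U_c$, by
\begin{equation}\label{rad}
\im(t+ir)^n=n(\gamma c)^{n-1},\qquad U_c(r)=\int_0^r t .
\end{equation}
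Differentiation gives $(n-1)\arccot(t/r)+\arccot t'=\pi$. Thus $U_c(|x|)$ solves \eqref{cot} in $\R^n\setminus\{0\}$. The function $U_c$ is continuous and increasing in $c$, and it tends to $\frac12r^2\cot\frac\pi n$ as $c\to0$. Moreover $\inf_r U_c'\to\infty$ as $c\to\infty$, because $t\geq|t+ir|\cos\frac\pi n$.

We write $f\simeq c|x|^{s}$ at the origin (resp.\ at infinity) if $r^{-s}f(rx)\to c|x|^s$ in $C^\infty_{loc}(\R^n\setminus\{0\})$ as $r\to0$ (resp.\ $r\to\infty$). By the implicit function theorem applied to \eqref{rad}, the quotient $t/(\gamma c\,r^{\gamma-1})$ is an analytic function of $r^{4-2\gamma}$ near $0$, with value $1$ at $0$. Hence $U_c(|x|)\simeq c|x|^\gamma$ at the origin.

\section{Removability of isolated singularities}\label{sec:rem}

Let $u\in C^2(B_\rho^*)$ solve \eqref{main}. After reducing $\rho$, it is smooth up to $\partial B_\rho$. Let $u^*$ be its extension given by $u^*(0)=\limsup_{x\to0}u(x)$. In the first two lemmas $\Theta$ may be negative. The first is a known tilting argument, cf.\ \cite{CLN}.

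\begin{lemma}\label{tilt}
If $u^*(0)$ is finite and $u^*$ is not a subsolution in $B_\rho$, then $u(x)\leq u^*(0)+p\cdot x-\eps|x|$ near the origin, for some $p\in\R^n$ and $\eps>0$.
\end{lemma}

\begin{proof}
There are $r>0$ and a quadratic polynomial $\varphi$ with $F(D^2\varphi)<\Theta$, $\varphi(0)=u^*(0)$, and $u<\varphi$ for $0<|x|\leq r$. If $\eps$ is small and $|q|\leq2\eps$, the function $u^*-\varphi-q\cdot x$ is negative on $\partial B_r$. By ellipticity it has no local maximum in $B_r^*$. So its maximum on $\overline B_r$ is attained at the origin and equals $0$. Minimizing in $q$ gives $u\leq\varphi-2\eps|x|$, and we take $p=D\varphi(0)$.
\end{proof}

\begin{lemma}\label{sub}
If $\Theta>-\Theta_c$, then $u$ is bounded from above and $u^*$ is a subsolution in $B_\rho$.
\end{lemma}

\begin{proof}
Fix $C>0$ with $\frac\pi2-(n-1)\arctan(2C)<\Theta$. Let $\ell$ be an affine function and $\Pi$ a hyperplane that misses the origin. The restriction of $u-\ell+C|x|^2$ to $\Pi\cap B_\rho$ has no local maximum. Indeed, at such a point $n-1$ eigenvalues of $D^2u$ would be at most $-2C$, which gives $F(D^2u)<\Theta$. Every $x\neq0$ lies on one of these hyperplanes, and therefore
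\begin{equation}\label{hyp}
\sup_{B_r^*}(u-\ell)\leq\max_{\partial B_r}(u-\ell)+Cr^2,\qquad 0<r\leq\rho .
\end{equation}
In particular $u$ is bounded from above. If $u^*$ were not a subsolution, $u^*(0)$ would be finite and Lemma \ref{tilt} would apply. Taking $\ell=u^*(0)+p\cdot x$ in \eqref{hyp}, we would get $0\leq-\eps r+Cr^2$ for all small $r$, which is false.
\end{proof}

\begin{lemma}\label{cont}
Let $\Theta\geq0$. Then $u$ extends continuously to the origin, and:
\begin{enumerate}
\item if $\Theta<\Theta_c$, the singularity is removable;
\item if $\Theta=\Theta_c$, then $u$ is of class $C^{0,\gamma}$ near the origin;
\item if $\Theta>\Theta_c$, then $u-\frac12\cot\sigma\,|x|^2$ is convex and Lipschitz in $B_\rho$.
\end{enumerate}
If the singularity is not removable, there are $p\in\R^n$ and $\eps>0$ such that, near the origin,
\begin{equation}\label{cone}
u(x)\geq u(0)+p\cdot x+\eps|x| .
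\end{equation}
\end{lemma}

\begin{proof}
(1) Lemma \ref{sub} applies to $u$ and to $-u$. So $u$ is bounded, $u^*$ is a subsolution and $-(-u)^*$ is a supersolution. By (A) we have $u^*\leq-(-u)^*$, and the two coincide.

(2) Let $S=\sup u+\rho^2\cot\frac\pi n$. For $y\in B^*_{\rho/8}$ choose $c=c(y)$ with $u(y)+U_c(\rho/2)=S$. By Lemma \ref{sub} and (A) in $B_{\rho/2}(y)\setminus\{y\}$,
$$u^*(x)\leq u(y)+U_c(|x-y|)\qquad\text{in } B_{\rho/2}(y).$$
For $|x-y|=\rho/4$ this yields $u(x)\leq S-\frac\rho4\inf U_c'$. These points satisfy $|x|\geq\rho/8$, so $c(y)$ is bounded by some $c_0$ independent of $y$. Hence $u(x)-u(y)\leq U_{c_0}(|x-y|)\leq C|x-y|^\gamma$ for all $x,y\in B^*_{\rho/8}$.

(3) The function $f=u-\frac12\cot\sigma\,|x|^2$ has positive definite Hessian in $B_\rho^*$. So it is convex on each chord of $B_\rho$ that misses the origin, and this gives $|Df|\leq\max_{\partial B_\rho}|Df|$. Thus $f$ has a Lipschitz extension, which is convex on the remaining chords by continuity.

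Finally, the extension of $u$ is always a subsolution. If it is not a supersolution, Lemma \ref{tilt} applied to $-u$ gives \eqref{cone}.
\end{proof}

\section{Non-removable isolated singularities}\label{sec:non}

In this section $u\in\cA_\Theta$. Until Subsection \ref{sub:crit} we assume $\Theta>\Theta_c$. By \eqref{cone}, the set $K=\partial u(0)$ has interior points.

\begin{definition}
The convex body $K=\partial u(0)$ is called the \emph{limit body} of $u$.
\end{definition}

Since $\sigma<\pi$, we can fix $\beta>0$, depending only on $n$ and $\sigma$, such that
$$\beta+\cot\sigma\geq1,\qquad n\arctan\beta-\sigma>\Theta_c .$$
Let $\tilde u=u+\frac\beta2|x|^2$, and define
\begin{equation}\label{leg}
w(\xi)=\max_{|x|\leq\rho}\big(x\cdot\xi-\tilde u(x)\big),\qquad \xi\in\R^n .
\end{equation}
As $\tilde u-\frac12|x|^2$ is convex, the maximizer is unique, equals $Dw(\xi)$, and is a $1$-Lipschitz function of $\xi$. The function $w$ is convex and non-negative, and $\{w=0\}=\{Dw=0\}=K$. Let $V=\{|Dw|<\rho\}$. Then $Dw:V\setminus K\to B_\rho^*$ is the inverse of the analytic diffeomorphism $D\tilde u$. So, in the coordinates $\xi$, the puncture has become the hypersurface $\partial K$.

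In $V\setminus K$ the eigenvalues $0<\mu_1\leq\dots\leq\mu_n\leq1$ of $D^2w$ are the numbers $1/(\lambda_i+\beta)$. Consider the analytic function
$$g(\mu)=\arctan\big((1+\beta^2)\mu-\beta\big)+\arctan\beta,\qquad\mu\in\R .$$
It satisfies $g(0)=0$, $g'>0$, and $g(\mu)=\arccot(\mu^{-1}-\beta)$ for $\mu>0$. Thus \eqref{cot} becomes
\begin{equation}\label{G}
G(D^2w):=\sum_{i=1}^n g(\mu_i)=\sigma\qquad\text{in }V\setminus K .
\end{equation}
Equivalently, $\frac\beta2|\xi|^2-(1+\beta^2)w$ solves \eqref{main} with the supercritical phase $n\arctan\beta-\sigma$. So the compactness in (B) holds for \eqref{G}. We write $L=G^{ij}(D^2w)\partial_{ij}$ for the linearized operator. The eigenvalues $g'(\mu_i)$ of its coefficient matrix lie in a fixed interval $[\Lambda^{-1},\Lambda]$. We also put
$$a=(\beta+\cot\sigma)^{-1},$$
which is the only solution of $g(a)=\sigma$.

\subsection{A boundary regularity lemma}

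\begin{lemma}\label{reg}
The hypersurface $\partial K$ is real analytic, and $w|_{V\setminus K}$ extends analytically across it. On $\partial K$ this extension has $D^2w=a\,\nu\otimes\nu$, where $\nu$ is the outer unit normal.
\end{lemma}

\begin{proof}
We first show that $K$ has only one supporting hyperplane at each boundary point. Suppose it has two at some point, which we move to $\xi=0$. Since $K$ has interior points, in suitable orthonormal coordinates
$$K\subset\{\xi_1+c|\xi'|\leq0\},\qquad \xi'=(\xi_1,\xi_2),\quad 0<c<1 .$$
For small $\eta>0$, let $b_0=\xi_1+c|\xi'|-\eta|\xi|$ and $\mathcal C=\{b_0>0\}$. The set $\overline{\mathcal C}\setminus\{0\}$ is disjoint from $K$, and $\xi'\neq0$ on it. For every symmetric matrix $(a^{ij})$ with eigenvalues in $[\Lambda^{-1},\Lambda]$ we have there
$$a^{ij}\partial_{ij}b_0\geq\big(c\Lambda^{-1}-(n-1)\Lambda\eta\big)|\xi|^{-1}>0 .$$
By homogeneity and compactness, $b=|\xi|^{-\tau}b_0$ also satisfies $a^{ij}\partial_{ij}b>0$ in $\mathcal C$ for all such matrices, if $\tau\in(0,1)$ is small.

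Choose $e$ with $-e$ in the interior of $K$. For $\xi$ near $0$ we have $w(\xi-e)=0$, so $\partial_ew(\xi)\geq w(\xi)$ by convexity. Hence, for a small $r>0$ and then a small $t>0$, we have $\partial_ew\geq tb$ on the boundary of $\mathcal C\cap B_r$. As $L(\partial_ew)=0$, the same inequality holds inside. This is impossible, because $|\partial_ew(\xi)|\leq|e||\xi|$ while $b$ is homogeneous of degree $1-\tau$. Therefore $\partial K$ is of class $C^1$.

Next, let $\xi^k\notin K$ converge to $\xi^0\in\partial K$, and put $\nu_0=\nu(\xi^0)$. Write $\xi^k=\eta^k+d_k\nu(\eta^k)$, where $\eta^k$ is the point of $K$ nearest to $\xi^k$, and let
$$w_k(\xi)=d_k^{-2}w(\eta^k+d_k\xi).$$
A subsequence converges in $C^1_{loc}(\R^n)$ to a convex function $w_\infty$. Since $\partial K$ is $C^1$, the zero sets of the $w_k$ converge to the half-space $\{\xi\cdot\nu_0\leq0\}$. So $w_\infty$ vanishes on it and, being convex, has the form $f(\xi\cdot\nu_0)$. In $\{\xi\cdot\nu_0>0\}$ the convergence is $C^2_{loc}$ by (B), and so $g(f'')=\sigma$ there. Consequently $D^2w(\xi^k)=D^2w_k(\nu(\eta^k))\to a\,\nu_0\otimes\nu_0$.

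Thus $w|_{V\setminus K}$ is $C^2$ up to $\partial K$. Since $G(0)=0\neq\sigma$, the lemma follows from (D).
\end{proof}

\subsection{Study of the limit body}

Let $d$ be the distance to $K$, and let $0\leq\kappa_1\leq\dots\leq\kappa_{n-1}$ be the principal curvatures of $\partial K$, evaluated at the nearest point. By Lemma \ref{reg}, outside $K$ we have $w=\frac a2d^2+d^3\psi$ with $\psi$ analytic up to $\partial K$. Then
$$D^2w=(a+6d\psi)\,Dd\otimes Dd+a\,d\,D^2d+O(d^2),$$
and so
\begin{equation}\label{eig}
\mu_i=a\kappa_i d+O(d^2)\quad(i<n),\qquad\mu_n=a+O(d).
\end{equation}

\begin{lemma}\label{curv}
All principal curvatures of $\partial K$ are positive. That is, $K\in\mathcal K$.
\end{lemma}

\begin{proof}
We work in a collar $\{0<d<d_0\}$ whose closure lies in $V$ and in which $\mu_{n-1}<\mu_n$. Suppose that a smooth function $\varphi$ touches $\mu_1$ from below at a point $\xi^0$ of the collar. Choose coordinates in which $D^2w(\xi^0)$ is diagonal, with entries $\mu_1=\dots=\mu_m<\mu_{m+1}\leq\dots\leq\mu_n$. Then, at $\xi^0$ and for every $k$,
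\begin{equation}\label{bcd}
w_{1jk}=\delta_{1j}\varphi_k\quad(j\leq m),\qquad
\varphi_{kk}\leq w_{11kk}-2\sum_{j>m}\frac{w_{1jk}^2}{\mu_j-\mu_1}.
\end{equation}
These relations are taken from \cite{BCD}. To check them, note that $D^2w(X,X)-\varphi|X|^2$ has a minimum at $\xi^0$ for each vector field $X$ with $X(\xi^0)\in{\rm span}(e_1,\dots,e_m)$. Constant fields give the first relation. The field $X=e_1-\sum_{j>m}(\mu_j-\mu_1)^{-1}w_{1j}e_j$, with the $\mu_j$ frozen at $\xi^0$, gives the second.

Differentiating \eqref{G} once gives $|w_{1nn}|\leq\Lambda^2\sum_{j<n}|w_{1jj}|$ at $\xi^0$. Differentiating it twice, and using this bound, we get
$$Lw_{11}\leq C\sum_{j,k}w_{1jk}^2\leq C_0\sum_{j<n}\sum_kw_{1jk}^2,$$
where $C_0$ depends only on $n$ and $\beta$. Together with \eqref{bcd}, this yields
$$L\varphi\leq C_0|D\varphi|^2+\sum_{m<j<n}\Big(C_0-\frac2{\Lambda\mu_j}\Big)\sum_kw_{1jk}^2 .$$
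By \eqref{eig} we may fix $d_0$ so small that $\mu_{n-1}\leq2/(\Lambda C_0)$ in the collar. We conclude that
\begin{equation}\label{hopf}
L\varphi\leq C_0|D\varphi|^2\qquad\text{at }\xi^0 .
\end{equation}

Now take $\varphi=t(e^d-1)$. Since $d$ is convex, $L\varphi\geq\Lambda^{-1}te^d$. So, for small $t>0$, we have $L\varphi>C_0|D\varphi|^2$ in the collar and $\varphi\leq\mu_1$ on its boundary. A negative minimum of $\mu_1-\varphi$ would contradict \eqref{hopf}. Hence $\mu_1\geq td$, and \eqref{eig} gives $\kappa_1\geq t/a$.
\end{proof}

\begin{remark}\label{polar}
Outside $K$ we have $x=Dw=d\,Y$, with $Y$ analytic and $Y=a\nu$ on $\partial K$. By Lemma \ref{curv}, $\nu:\partial K\to\S^{n-1}$ is a diffeomorphism. So $r=|x|$ and $\omega=x/|x|$ are analytic coordinates up to $\partial K$, and $u$, $Du$ are analytic functions of $(r,\omega)\in[0,r_0)\times\S^{n-1}$. Maximizing $x\cdot\xi-\frac a2d^2+O(d^3)$ in $\xi$, we obtain
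$$u(r\omega)=r\,h_K(\omega)+\tfrac12r^2\cot\sigma+O(r^3).$$
\end{remark}

\subsection{The critical phase}\label{sub:crit}

We now let $\Theta=\Theta_c$. Denote by $\cN$ the open set of symmetric matrices with $n-1$ positive eigenvalues and one negative eigenvalue. Then
\begin{equation}\label{inv}
F(M)=\Theta_c-F(M^{-1}),\qquad M\in\cN .
\end{equation}

\begin{lemma}\label{lead}
There is $c>0$ such that $u\simeq c|x|^\gamma$ at the origin.
\end{lemma}

\begin{proof}
Let $c=\liminf_{x\to0}u(x)/|x|^\gamma$, which is finite by Lemma \ref{cont}. By \eqref{cone}, for a small $r$ and then a small $c'>0$, we have $u-p\cdot x\geq U_{c'}$ on $\partial B_r$. By (A) this holds in $B_r^*$. So $c\geq c'>0$. Put $\Phi=c|x|^\gamma$.

The function $u_r(x)=r^{-\gamma}u(rx)$ solves $F_\eps(D^2u_r)=0$, where $\eps=r^{2-\gamma}$ and
$$F_\eps(M)=\eps^{-1}\big(F(M/\eps)-\Theta_c\big).$$
By \eqref{inv}, $F_\eps$ converges in $C^\infty_{loc}(\cN)$ to $F_0(M)=-\tr M^{-1}$, whose derivative $M^{-2}$ is positive definite. Observe that $D^2\Phi\in\cN$ and $F_0(D^2\Phi)=0$.

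Choose $x_k\to0$ realizing the lower limit, and let $r_k=|x_k|$. By Lemma \ref{cont}, a subsequence of $u_{r_k}$ converges locally uniformly to a function $u_\infty\geq\Phi$, and the set $Z=\{x\neq0:u_\infty=\Phi\}$ is nonempty. We show by Hopf's argument that $Z=\R^n\setminus\{0\}$.

Otherwise, some closed ball $\overline B_R(y_1)\subset\R^n\setminus\{0\}$ meets $Z$ only at one boundary point $y_2$. Let $D$ be a small closed ball centered at $y_2$, and let $b=e^{-s|x-y_1|^2}-e^{-sR^2}$, with $s$ so large that $\tr((D^2\Phi)^{-2}D^2b)>0$ on $D$. For small $t>0$, the function $\varphi=\Phi+tb$ satisfies $D^2\varphi\in\cN$ and $F_0(D^2\varphi)>0$ on $D$. Moreover, $u_\infty-\varphi$ is positive on $\partial D$ and vanishes at $y_2$. So for large $k$ the function $u_{r_k}-\varphi$ has an interior minimum in $D$. At that point $0=F_\eps(D^2u_{r_k})\geq F_\eps(D^2\varphi)>0$, a contradiction.

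Hence $u_\infty=\Phi$. Given $c''>c$, it follows that $u\leq U_{c''}$ on $\partial B_{r_k}$ for large $k$, and thus in $B_{r_k}^*$ by (A). Therefore $u(x)/|x|^\gamma\to c$.

Finally, let $\Phi_r(x)=r^{-\gamma}U_c(r|x|)$. The difference $f_r=u_r-\Phi_r$ tends to $0$ locally uniformly, and solves $F_\eps(D^2\Phi_r(x)+D^2f_r)=0$. On balls away from the origin, these operators satisfy the hypotheses of (E) uniformly for small $r$. So $f_r\to0$ in $C^2_{loc}(\R^n\setminus\{0\})$ with local $C^{2,\alpha}$ bounds, and Schauder estimates give convergence in $C^\infty_{loc}$.
\end{proof}

The map $T=D\Phi$ is a diffeomorphism of $\R^n\setminus\{0\}$, homogeneous of degree $\gamma-1<0$. Its inverse is
\begin{equation}\label{T}
T^{-1}(y)=-D\big(A|y|^{2-n}\big),\qquad A=\frac{(\gamma c)^{n-1}}{n-2}.
\end{equation}
By Lemma \ref{lead}, $T^{-1}\circ Du$ extends to a $C^1$ map that fixes the origin and has differential $I$ there. So $Du$ is a diffeomorphism from a punctured neighborhood of the origin onto a neighborhood of infinity. On the latter we define
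\begin{equation}\label{v}
v(y)=u(x)-x\cdot y,\qquad y=Du(x).
\end{equation}
Then $Dv=-x$ and $D^2v=-(D^2u)^{-1}$. From \eqref{inv} and Lemma \ref{lead} we get
\begin{equation}\label{veq}
F(D^2v)=0,\qquad v\simeq A|y|^{2-n}\ \text{ at infinity}.
\end{equation}
Let $H$ be the Kelvin transform of $v$, that is,
\begin{equation}\label{kel}
v(y)=|z|^{n-2}H(z),\qquad z=y/|y|^2 .
\end{equation}

\begin{lemma}\label{kelvin}
Under \eqref{kel}, and where $|D^2v|<1$, the equation $F(D^2v)=0$ is equivalent to an equation
\begin{equation}\label{Heq}
\Delta H=P(z,H,DH,D^2H),
\end{equation}
where $P$ depends only on $n$, is real analytic near $\{z=0\}$, and vanishes on $\{z=0\}$. The function $H$ associated to $u$ extends analytically to $z=0$, with $H(0)=A>0$.
\end{lemma}

\begin{proof}
Differentiating \eqref{kel}, we find $Dv=|z|^{n-2}W$ and $D^2v=|z|^{n-2}N$, where
\begin{align*}
W&=|z|^2DH-\big((n-2)H+2z\cdot DH\big)z,\\
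N&=|z|^2DW-\big(2(z\cdot D)W+(n-2)W\big)\otimes z .
\end{align*}
The entries of $N$ are polynomials in $(z,H,DH,D^2H)$ that vanish to second order on $\{z=0\}$. Kelvin's identity says that $\tr N=|z|^4\Delta H$. Expanding the arctangent in power series, we obtain \eqref{Heq} with
$$P=\sum_{j\geq1}\frac{(-1)^{j+1}}{2j+1}\,|z|^{2j(n-2)-4}\,\tr N^{2j+1}.$$
The exponent of $|z|$ is even, and it is negative only for $n=3$, $j=1$, when it equals $-2$. Modulo $|z|^2$ the matrix $N$ is a tensor product of two vectors. So $\tr N^3\equiv(\tr N)^3\equiv0$ modulo $|z|^2$. Thus every term of the series is a polynomial, and the $j$-th one vanishes to order $2jn-2$ on $\{z=0\}$. As $N$ vanishes on that set, the series converges in a complex neighborhood of it. This proves the first assertion.

By \eqref{veq}, $H(z)\to A$ as $z\to0$. Also $\Delta v=O(|y|^{-3n})$ and $D\Delta v=O(|y|^{-3n-1})$. Hence $\Delta H=|z|^{-n-2}\Delta v$ is $O(|z|^{2n-2})$, with gradient $O(|z|^{2n-3})$, and it extends as a $C^1$ function. Isolated singularities of bounded harmonic functions are removable, so $H$ is $C^{2,\alpha}$ near $0$. It solves \eqref{Heq}, which is analytic and elliptic there. Therefore $H$ is analytic \cite{Mo}.
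\end{proof}

\begin{definition}
The \emph{Cauchy data at infinity} of $u$ are the germs $f_0=H|_{z_n=0}$ and $f_1=\partial_{z_n}H|_{z_n=0}$. By Lemma \ref{kelvin}, $(f_0,f_1)\in\mathcal P$.
\end{definition}

\section{Existence of singularities with prescribed data}\label{sec:ex}

We now reverse both constructions.

\begin{theorem}\label{exist}
If $\Theta>\Theta_c$, every $K\in\mathcal K$ is the limit body of some $u\in\cA_\Theta$. If $\Theta=\Theta_c$, every pair in $\mathcal P$ gives the Cauchy data at infinity of some $u\in\cA_\Theta$.
\end{theorem}

\begin{proof}
Let $\Theta>\Theta_c$ and $K\in\mathcal K$. We split the argument into claims.

\begin{claim}\label{c1}
The Cauchy problem
\begin{equation}\label{cp1}
G(D^2w)=\sigma,\qquad w=0,\ \ Dw=0\ \text{ on }\partial K
\end{equation}
has a unique germ of real analytic solution along $\partial K$.
\end{claim}

\begin{proof}[Proof of Claim \ref{c1}]
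The data force $D^2w=w_{\nu\nu}\,\nu\otimes\nu$ on $\partial K$, and then the equation forces $w_{\nu\nu}=a$. Since $g'(a)>0$, the equation can be solved analytically for the second normal derivative near these $2$-jets. The Cauchy-Kovalevskaya theorem gives a unique local solution at each point of $\partial K$, and these solutions agree on overlaps.
\end{proof}

Formula \eqref{eig} holds for this solution. So $D^2w>0$ on $\{0<d\leq d_0\}$ for a small $d_0$. We redefine $w$ to be $0$ on $K$. It becomes a $C^{1,1}$ convex function on the convex set $V_0=\{d\leq d_0\}$, positive outside $K$.

\begin{claim}\label{c2}
$Dw$ is a diffeomorphism from $\{0<d<d_0\}$ onto a punctured neighborhood of the origin.
\end{claim}

\begin{proof}[Proof of Claim \ref{c2}]
It is a local diffeomorphism. If $Dw$ takes the same value at two points of $V_0$, then $w$ is affine on the segment between them, and so both lie in $K$. Thus $Dw$ is injective and non-zero on $V_0\setminus K$. For small $x\neq0$, the maximum of $x\cdot\xi-w(\xi)$ on $V_0$ is attained at an interior point, because $w>0$ on $\partial V_0$. At that point $Dw=x$.
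\end{proof}

For small $x$, define
$$u(x)=\max_{\xi\in V_0}\big(x\cdot\xi-w(\xi)\big)-\tfrac\beta2|x|^2 .$$
By Claim \ref{c2}, $u$ is analytic for $x\neq0$, and its Hessian has eigenvalues $\mu_i^{-1}-\beta$. So it solves \eqref{cot}. Moreover $u(0)=0$, and $\partial u(0)$ is the set of minima of $w$, which is $K$. In particular $u$ is not differentiable at the origin, and $u\in\cA_\Theta$ by (B).

Now let $\Theta=\Theta_c$ and $(f_0,f_1)\in\mathcal P$.

\begin{claim}\label{c3}
Equation \eqref{Heq} has a unique germ of real analytic solution at $z=0$ with $H=f_0$ and $\partial_{z_n}H=f_1$ on $\{z_n=0\}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{c3}]
At $z=0$ the equation reduces to $\Delta H=0$. So it determines $\partial^2_{z_n}H(0)$, and it can be solved analytically for $\partial_{z_n}^2H$ near the resulting $2$-jet. The Cauchy-Kovalevskaya theorem applies.
\end{proof}

Define $v$ by \eqref{kel}. It satisfies \eqref{veq} with $A=f_0(0)$. With $T$ as in \eqref{T}, the map $-Dv\circ T$ extends to a $C^1$ map that fixes the origin and has differential $I$ there. So $x=-Dv(y)$ is a diffeomorphism from a neighborhood of infinity onto a punctured neighborhood of the origin. Put $u(x)=v(y)+x\cdot y$. Then $Du=y$ and $D^2u=-(D^2v)^{-1}\in\cN$, so $u$ solves \eqref{main} by \eqref{inv}. As $x\to0$ we have $u\to0$ and $|Du|\to\infty$. Hence $u\in\cA_\Theta$, and by construction its Cauchy data at infinity are $(f_0,f_1)$.
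\end{proof}

\section{Classification theorems and examples}\label{sec:cl}

The continuity statement and item (1) of Theorem \ref{th1} are contained in Lemma \ref{cont}. The next result is the precise form of items (2) and (3).

\begin{theorem}\label{class}
If $\Theta>\Theta_c$, the limit body defines a bijection $\cA_\Theta\to\mathcal K$. If $\Theta=\Theta_c$, the Cauchy data at infinity define a bijection $\cA_\Theta\to\mathcal P$.
\end{theorem}

\begin{proof}
The maps are well defined by Lemmas \ref{reg}, \ref{curv} and \ref{kelvin}, and they are onto by Theorem \ref{exist}.

Suppose that two solutions have the same limit body $K$. By Lemma \ref{reg}, the restrictions of their transforms \eqref{leg} to the exterior of $K$ extend to analytic solutions of \eqref{cp1}. So the transforms agree near $K$, by Claim \ref{c1}. For small $x$, the value $\tilde u(x)$ is the maximum of $x\cdot\xi-w(\xi)$ over any fixed compact neighborhood of $K$. Hence the two germs are equal.

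Suppose that two solutions of critical phase have the same Cauchy data at infinity. By Lemma \ref{kelvin} and Claim \ref{c3} they have the same $H$, and so the same $v$. This function determines $u$ through $x=-Dv(y)$ and \eqref{v}.
\end{proof}

We turn to entire solutions. The use of the volumes $m_j$ as parameters is modeled on the Monge-Amp\`ere case \cite{JX}.

\begin{proof}[Proof of Theorem \ref{th2}]
Let $S=\{p_1,\dots,p_k\}$. A solution in $\R^n\setminus S$ has an asymptotic polynomial $Q$ by (C), and it extends to a continuous subsolution on $\R^n$ by Lemmas \ref{sub} and \ref{cont}. By (B) and \eqref{cone}, $\vol\partial u(p_j)=0$ exactly when $p_j$ is removable. It remains to prove uniqueness and existence for given $Q$ and $m_1,\dots,m_k$.

\emph{Uniqueness.} Let $u_1,u_2$ have the same data, and suppose that $M=\max(u_1-u_2)>0$. In $\R^n\setminus S$ the difference solves a linear elliptic equation without lower order terms. By the strong maximum principle, $M$ is attained only on $S$, say at $p_j$. So $u_1-u_2<M$ on a small sphere around $p_j$. For small $\eps>0$ and $|q|\leq\eps$, the maximum principle in the punctured ball gives $u_1-u_2-q\cdot(x-p_j)\leq M$. Hence $u_1-u_2\leq M-\eps|x-p_j|$ near $p_j$. This implies $\partial u_1(p_j)+\overline B_\eps\subset\partial u_2(p_j)$, which contradicts the equality of the volumes.

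\emph{Existence.} We use Perron's method. Let $\mathcal S$ be the family of continuous subsolutions $\psi$ on $\R^n$ with $\psi-Q\to0$ at infinity and $\vol\partial\psi(p_j)\geq m_j$ for all $j$. By (A), all of them satisfy $\psi\leq Q$.

Let us first find an element of $\mathcal S$. Put $E=(I+(D^2Q)^2)^{1/2}$. The linearization of $F$ at $D^2Q$ is the Laplacian in the variable $Ex$. So $\phi=-|Ex|^{-1/2}$ satisfies
$$F(D^2Q+D^2\phi)=\Theta+\tfrac12\big(n-\tfrac52\big)|Ex|^{-5/2}+O(|x|^{-5})\geq\Theta$$
for $|Ex|\geq R$, with $R$ large. On $\{|Ex|\leq R\}$, redefine $\phi$ as the affine function of $|Ex|$ that matches it to first order. There $\phi$ is convex, with a conical point at the origin. Thus $F(D^2Q+D^2\phi)\geq\Theta$ almost everywhere. By the convexity in (B), the function
$$\psi_0(x)=Q(x)+\frac{t^2}k\sum_{j=1}^k\phi\Big(\frac{x-p_j}t\Big)$$
satisfies $F(D^2\psi_0)\geq\Theta$ almost everywhere. It is locally $C^{1,1}$ off $S$, and no smooth function touches it from above on $S$. So it is a subsolution. Each $\partial\psi_0(p_j)$ is a translate of $t/k$ times a fixed solid ellipsoid, so $\psi_0\in\mathcal S$ for large $t$.

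Let $u=\sup\mathcal S$. Then $\psi_0\leq u\leq Q$, and $u$ is semiconvex. So it is a continuous subsolution. Choose $\psi_i\in\mathcal S$ with $\psi_i(p_j)\to u(p_j)$. By \eqref{subd} and $\psi_i\leq u$, the sets $\partial\psi_i(p_j)$ are uniformly bounded, and all their limit points belong to $\partial u(p_j)$. Hence $\vol\partial u(p_j)\geq m_j$, and $u\in\mathcal S$.

If $u$ failed to be a supersolution at a point outside $S$, the usual local lifting would give a larger element of $\mathcal S$. So $u$ is a solution off $S$, analytic by (B). Suppose finally that $\vol\partial u(p_j)>m_j$. Take a convex body $K'$ in the interior of $\partial u(p_j)$ with $\vol K'\geq m_j$, and let
$$\chi(x)=u(p_j)+\eta+h_{K'}(x-p_j)+\tfrac12\cot(\sigma/n)\,|x-p_j|^2 .$$
This is the sum of a convex function and a quadratic solution, so it is a subsolution. For a small $r$ and then a small $\eta>0$, we have $\chi<u$ on $\partial B_r(p_j)$ by \eqref{subd}. Replacing $u$ by $\max\{u,\chi\}$ in $B_r(p_j)$, we obtain an element of $\mathcal S$ that exceeds $u$ at $p_j$. This contradiction ends the proof.
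\end{proof}

\begin{examples}
Let $\sigma<\pi$ and $b=(b_1,\dots,b_n)\in(0,\infty)^n$. We write down a piece of a Lawlor neck \cite{Law} that is a graph over $\R^n\setminus\{0\}$. For $\theta\in[0,\sigma)$, define $s(\theta)>-\min_jb_j^2$ by
\begin{equation}\label{s}
\prod_{j=1}^n\Big(1+\frac s{b_j^2}\Big)=\frac{\sin^2\sigma}{\sin^2(\sigma-\theta)},
\end{equation}
and set
$$R_j=\sqrt{b_j^2+s},\qquad J=\sum_jR_j^{-2},\qquad\varphi_j(\theta)=\int_0^\theta\frac{d\theta}{JR_j^2},\qquad\zeta_j=R_je^{i\varphi_j}.$$
Then $\sum_j\varphi_j=\theta$ and $s'J=2\cot(\sigma-\theta)$, so that
\begin{equation}\label{zeta}
\overline{\zeta_j}\,\zeta_j'=\frac{e^{i(\sigma-\theta)}}{J\sin(\sigma-\theta)} .
\end{equation}
The argument of $\zeta_j'$ is $\sigma-\theta+\varphi_j\in(0,\sigma]$. As $\theta\to\sigma$ we have $R_j\to\infty$, and $\varphi_j$ tends to a number $\alpha_j(b)\in(0,\sigma)$. So $\im\zeta_j$ increases from $0$ to $\infty$. Therefore, if
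$$x_j=\omega_j\im\zeta_j(\theta),\qquad y_j=\omega_j\re\zeta_j(\theta),\qquad\omega\in\S^{n-1},$$
the map $(\theta,\omega)\mapsto x$ is a diffeomorphism from $(0,\sigma)\times\S^{n-1}$ onto $\R^n\setminus\{0\}$. By \eqref{zeta}, $y\cdot dx-x\cdot dy=d\theta/J$. Hence $y=Du_b(x)$ for the even function
$$u_b=\frac12\,x\cdot y+\frac12\int_0^\theta\frac{d\theta}J .$$

The Jacobian of $(\theta,\omega)\mapsto y+ix$ is $\prod_j\zeta_j\cdot\sum_j\omega_j^2\zeta_j'/\zeta_j$, which has argument $\sigma$ by \eqref{zeta}. So $\det(D^2u_b+iI)$ has constant argument, and $\sum_j\arccot\lambda_j$ is constant. At $\omega=e_1$ the eigenvalues are $\cot(\sigma-\theta+\varphi_1),\cot\varphi_2,\dots,\cot\varphi_n$, and so the constant is $\sigma$. Thus $u_b$ solves \eqref{main} in $\R^n\setminus\{0\}$. Its limit body is the ellipsoid $\{\sum y_j^2/b_j^2\leq1\}$. Since $y_j=x_j\cot\varphi_j$, its asymptotic polynomial is $\frac12\sum x_j^2\cot\alpha_j(b)$ plus a constant.
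\end{examples}

\begin{corollary}\label{cor}
Let $\Theta>\Theta_c$. A solution $u\in C^2(\R^n\setminus\{0\})$ of \eqref{main} is either a quadratic polynomial or, after a rotation of $\R^n$ and the addition of an affine function, one of the functions $u_b$. In particular, a germ in $\cA_\Theta$ extends to a solution in $\R^n\setminus\{0\}$ if and only if its limit body is an ellipsoid.
\end{corollary}

\begin{proof}
The map $\alpha=(\alpha_1,\dots,\alpha_n)$ is continuous and satisfies $\alpha(tb)=\alpha(b)$ for $t>0$. We restrict it to $\{\prod b_j=1\}$, and view it as a map into the open simplex $\{\alpha_j>0,\ \sum\alpha_j=\sigma\}$. It is injective: if $\alpha(b)=\alpha(b')$, then $u_b-u_{b'}$ is constant by Theorem \ref{th2}, so the limit bodies agree.

It is also proper. Let $b_i$ and $b_j$ be the largest and the smallest entry of $b$. From \eqref{s}, treating the cases $s\geq0$ and $s<0$ separately, we get
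$$\frac1{JR_i^2}\leq\frac{b_j^2+s}{b_i^2+s}\leq\frac{b_j^2}{b_i^2}\,\max\Big\{1,\frac{\sin^2\sigma}{\sin^2(\sigma-\theta)}\Big\}.$$
The left-hand side is at most $1$. If $b$ leaves every compact set, then $b_j/b_i\to0$, and $\alpha_i(b)\to0$ by dominated convergence. So the image of $\alpha$ is closed. It is open by invariance of domain, and hence it is the whole simplex.

Now let $u$ have data $(Q,m_1)$ as in Theorem \ref{th2}. If $m_1=0$, then $u=Q$. Otherwise, rotate so that $D^2Q$ is diagonal, and choose $b$ such that $D^2Q={\rm diag}(\cot\alpha_j(b))$ and the limit body of $u_b$ has volume $m_1$. By the uniqueness in Theorem \ref{th2}, $u-u_b$ is affine. The last assertion follows from Theorem \ref{class}, since adding a linear function to $u$ translates its limit body.
\end{proof}

\begin{thebibliography}{GJM2}

\bibitem[ACG]{ACG} J.A. Aledo, R.M.B. Chaves, J.A. G\'alvez, The Cauchy problem for improper affine spheres and the Hessian one equation, \emph{Trans. Amer. Math. Soc.} {\bf 359} (2007).

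\bibitem[BCD]{BCD} S. Brendle, K. Choi, P. Daskalopoulos, Asymptotic behavior of flows by powers of the Gaussian curvature, \emph{Acta Math.} {\bf 219} (2017).

\bibitem[Ca]{Ca} L. Caffarelli, The regularity of free boundaries in higher dimensions, \emph{Acta Math.} {\bf 139} (1977).

\bibitem[CF]{CF} L. Caffarelli, A. Friedman, Convexity of solutions of semilinear elliptic equations, \emph{Duke Math. J.} {\bf 52} (1985).

\bibitem[CLN]{CLN} L. Caffarelli, Y.Y. Li, L. Nirenberg, Some remarks on singular solutions of nonlinear elliptic equations III, \emph{Comm. Pure Appl. Math.} {\bf 66} (2013).

\bibitem[DG]{DG} B. Dimler, F. Gaia, Special Lagrangians with multiple isolated singularities, arXiv:2607.26302.

\bibitem[GJM1]{GJM1} J.A. G\'alvez, A. Jim\'enez, P. Mira, A classification of isolated singularities of elliptic Monge-Amp\`ere equations in dimension two, \emph{Comm. Pure Appl. Math.} {\bf 68} (2015).

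\bibitem[GJM2]{GJM2} J.A. G\'alvez, A. Jim\'enez, P. Mira, Isolated singularities of the prescribed mean curvature equation in Minkowski $3$-space, arXiv:1703.02368.

\bibitem[GMM]{GMM} J.A. G\'alvez, A. Mart\'{\i}nez, P. Mira, The space of solutions to the Hessian one equation in the finitely punctured plane, \emph{J. Math. Pures Appl.} {\bf 84} (2005).

\bibitem[HM]{HM} Q. Han, I. Marchenko, Solutions of the special Lagrangian equation near infinity, preprint (2025).

\bibitem[HL1]{HL1} F.R. Harvey, H.B. Lawson, Calibrated geometries, \emph{Acta Math.} {\bf 148} (1982).

\bibitem[HL2]{HL2} F.R. Harvey, H.B. Lawson, Dirichlet duality and the nonlinear Dirichlet problem, \emph{Comm. Pure Appl. Math.} {\bf 62} (2009).

\bibitem[HTW]{HTW} G. Huang, L. Tang, X.-J. Wang, Regularity of free boundary for the Monge-Amp\`ere obstacle problem, \emph{Duke Math. J.} {\bf 173} (2024).

\bibitem[JX]{JX} T. Jin, J. Xiong, Solutions of some Monge-Amp\`ere equations with isolated and line singularities, \emph{Adv. Math.} {\bf 289} (2016).

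\bibitem[Jo]{Jo} K. J\"orgens, Harmonische Abbildungen und die Differentialgleichung $rt-s^2=1$, \emph{Math. Ann.} {\bf 129} (1955).

\bibitem[KN]{KN} D. Kinderlehrer, L. Nirenberg, Regularity in free boundary problems, \emph{Ann. Scuola Norm. Sup. Pisa} (4) {\bf 4} (1977).

\bibitem[Lab]{Lab} D. Labutin, Potential estimates for a class of fully nonlinear elliptic equations, \emph{Duke Math. J.} {\bf 111} (2002).

\bibitem[Law]{Law} G. Lawlor, The angle criterion, \emph{Invent. Math.} {\bf 95} (1989).

\bibitem[Lee]{Lee} K.-A. Lee, \emph{Obstacle problems for the fully nonlinear elliptic operators}, Ph.D. thesis, New York University (1998).

\bibitem[Li]{Li} C. Li, Nonpolynomial entire solutions of the special Lagrangian equation with critical phase, arXiv:2611.34517.

\bibitem[LLY]{LLY} D. Li, Z. Li, Y. Yuan, A Bernstein problem for special Lagrangian equations in exterior domains, \emph{Adv. Math.} {\bf 361} (2020).

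\bibitem[LB]{LB} Z. Liu, J. Bao, Symmetry of solutions of minimal gradient graph equations on punctured space, preprint (2021).

\bibitem[Mo]{Mo} C.B. Morrey, On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations I, II, \emph{Amer. J. Math.} {\bf 80} (1958).

\bibitem[NV]{NV} N. Nadirashvili, S. Vl\u{a}du\c{t}, Singular solution to special Lagrangian equations, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} {\bf 27} (2010).

\bibitem[Sa1]{Sa1} O. Savin, The obstacle problem for Monge-Amp\`ere equation, \emph{Calc. Var. Partial Differential Equations} {\bf 22} (2005).

\bibitem[Sa2]{Sa2} O. Savin, Small perturbation solutions for elliptic equations, \emph{Comm. Partial Differential Equations} {\bf 32} (2007).

\bibitem[TW]{TW} N.S. Trudinger, X.-J. Wang, Hessian measures II, \emph{Ann. of Math.} {\bf 150} (1999).

\bibitem[WY1]{WY1} D. Wang, Y. Yuan, Singular solutions to special Lagrangian equations with subcritical phases and minimal surface systems, \emph{Amer. J. Math.} {\bf 135} (2013).

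\bibitem[WY2]{WY2} D. Wang, Y. Yuan, Hessian estimates for special Lagrangian equations with critical and supercritical phases in general dimensions, \emph{Amer. J. Math.} {\bf 136} (2014).

\bibitem[Wa]{Wa} M. Warren, Nonpolynomial entire solutions to $\sigma_k$ equations, \emph{Comm. Partial Differential Equations} {\bf 41} (2016).

\bibitem[Yu]{Yu} Y. Yuan, Global solutions to special Lagrangian equations, \emph{Proc. Amer. Math. Soc.} {\bf 134} (2006).

\end{thebibliography}

\end{document}
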